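\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LN}{\mathrm{LOCC}_{\mathbb{N}}}
\newcommand{\LC}{\overline{\mathrm{LOCC}}}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\Rej}{\mathrm{Rej}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cur}{cur}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\Reach}{Reach}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\Sim}{sim}
\DeclareMathOperator{\leak}{leak}

\title{The Undecidability of Local Operations and\\ Classical Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

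\begin{abstract}
We ask whether one can decide what two parties can do to a shared quantum
system by local operations and classical communication (LOCC). We prove that
no algorithm decides whether a given bipartite measurement with rational
entries has an LOCC implementation, and that no algorithm decides whether one
copy of a bipartite mixed state can be converted into another given state.
Both results hold in a fixed finite dimension. They hold for exact protocols
with finitely many rounds, for protocols with infinitely many rounds, and for
approximation with vanishing error. It follows that the set of LOCC
measurements and its closure are in general not semialgebraic, and that the
number of rounds needed has no computable bound. The proof carries the
two-counter simulation that Ummels and Wojtczak devised for Nash equilibria of
stochastic games over to protocol trees.
\end{abstract}

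\section{Introduction}

We consider two parties, Alice and Bob, each of whom holds one part of a
finite-dimensional quantum system. They act in rounds. In a round, one of them
measures his or her part and announces the outcome, and the announcements made
so far determine who measures next and how. The operations that can be carried
out in this way are known as \emph{LOCC}, for local operations and classical
communication.

The theory of entanglement is built on this class: one state counts as at
least as entangled as another if LOCC can turn the first into the second.
Nevertheless, no usable description of the class is known. Every LOCC
measurement is \emph{separable}, meaning that its elements are sums of tensor
products of positive operators. Bennett et al.~\cite{Bennett99} showed in 1999
that the converse fails, even if vanishing error is allowed. In the same year,
Nielsen~\cite{Nielsen99} characterised convertibility between bipartite
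\emph{pure} states by finitely many inequalities. These papers left two basic
problems. The \emph{implementation problem} is to recognise the LOCC
operations among the separable ones. The \emph{conversion problem} is to
decide whether one given mixed state can be turned into another.

Each problem has several versions. One may require an exact protocol with
finitely many rounds, allow infinitely many rounds, or ask only for protocols
of arbitrarily small error. The three resulting classes of operations are
different~\cite{CLMOW14}. If a bound on the number of rounds is given, both
problems are decidable. Without such a bound, to our knowledge, decidability
was open in all three versions.

We show that all of these problems are undecidable. For the implementation
problem this is true already for measurements with fixed dimension and a fixed
number of outcomes (Theorem~\ref{thm:meas}). For the conversion problem it is
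true for one fixed initial state (Theorem~\ref{thm:conv}). It is also
undecidable whether LOCC can discriminate given states as well as a global
measurement can (Corollary~\ref{cor:disc}).

The method comes from game theory. Ummels and Wojtczak~\cite{UW09} proved that
the existence of a pure Nash equilibrium with prescribed payoffs in a
stochastic game is undecidable. Their game has a main line that survives each
step with probability $\frac12$ and otherwise exits into a side gadget.
Counter values appear as powers of $\frac12$, and two teams of players are
responsible for the even and the odd steps. Consecutive counter values are
compared through inequalities whose total is fixed, so that each of them must
be an equality. We use the same scheme, with Alice and Bob as the two teams.
Since they have no incentives that we could exploit, the fixed totals have to
come from elsewhere: a protocol preserves the expectation of every function
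that is affine in each party's position separately. Three further steps are
needed. A localisation argument covers limits of protocols. A padding argument
lets us write down the measurement without knowing the computation. Finally, a
rigid entangled subspace reduces implementation to conversion.

Since our results are lower bounds, we work with two parties only, and they
extend at once to more. We make no attempt to keep the dimension small, and we
do not compute it. The results concern exact membership in a set or in its
closure. They do not say that the distance to LOCC is impossible to
approximate.

\subsubsection*{Related Work}
Chitambar et al.~\cite{CLMOW14} laid out the hierarchy of LOCC classes and
bounded the number of outcomes needed in each round. Cohen~\cite{Cohen11} gave
a procedure that finds a protocol for given product Kraus operators within any
given number of rounds. Necessary conditions for implementation with vanishing
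error appear in \cite{Bennett99,KKB11,CLMO13}. Some tasks need infinitely many
rounds~\cite{Chitambar11}, and there are conversions of bipartite states, of
growing dimension, that need arbitrarily many rounds~\cite{CH17}.
Gour~\cite{Gour05} showed that finitely many entanglement monotones do not
characterise mixed-state conversion. None of this excludes an algorithm. The
best computational lower bound that we know of is NP-hardness, which state
conversion and channel implementation inherit from separability
testing~\cite{Gurvits03}.

Wolf, Cubitt and P\'erez-Garc\'{\i}a~\cite{WCP11} asked which problems of
quantum information theory are undecidable. The results in
\cite{WCP11,EMG12,SS21} concern sequences of operations from a given finite
list, and the result in~\cite{JNVWY20} concerns entanglement of unbounded
dimension. In our setting the dimension is fixed and the parties may use any
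local operation, so the instance alone must force them to follow a
computation.

Our geometric language is the bi-convexity of Aumann and Hart~\cite{AH86}.
Basu et al.\ used similar hulls to study classical secure
computation~\cite{BKMN22}, and later obtained a decision procedure for their
problem, in which the hull is generated by a finite set~\cite{BKMN25}. Our
hulls are generated by finitely many polytopes. Further borrowed ideas are
credited where they occur.

\section{LOCC protocols}

All Hilbert spaces are complex and finite-dimensional, and they come with a
standard basis. A \emph{state} is a positive semidefinite operator of
trace~$1$. A \emph{measurement} with a finite outcome set $O$ is a tuple
$E=(E_\kappa)_{\kappa\in O}$ of positive semidefinite operators whose sum is
the identity~$I$. These objects are \emph{rational} if their entries are.

A \emph{protocol} is a finite rooted tree in which every inner node is owned
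by Alice or by Bob. The edges leaving a node are labelled by linear maps
$K_1,\dots,K_j$ on the owner's current space such that
$\sum_iK_i^\dagger K_i=I$. The maps may change the dimension, so shared
randomness, ancillas and discarding are all covered. The depth of the tree is
the number of \emph{rounds}.

For a node $w$, let $K_w$ and $L_w$ be the compositions of Alice's and of
Bob's maps on the path to~$w$. Put $A_w=K_w^\dagger K_w$ and
$B_w=L_w^\dagger L_w$. At the root, both operators equal~$I$. If Alice owns
$w$, then $A_w$ is the sum of the operators $A_{w'}$ of its children, and
$B_{w'}=B_w$ for each child. The same holds for Bob with the roles exchanged.
Conversely, every labelling of a tree by positive semidefinite operators with
these properties comes from a protocol, provided that the operators being
split are positive definite. Indeed, Alice can use the maps
$A_{w'}^{1/2}A_w^{-1/2}$, and similarly for Bob.

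If the leaves are labelled by outcomes, the protocol \emph{implements} the
measurement given by
\[E_\kappa=\sum_{w\text{ labelled }\kappa}A_w\otimes B_w .\]
If all leaves have the same output spaces, it implements the \emph{channel}
\[Z\mapsto\sum_{w\text{ leaf}}(K_w\otimes L_w)Z(K_w\otimes L_w)^\dagger .\]

\section{Implementation and conversion}\label{sec:problems}

Fix the local spaces and an outcome set. We write $\LN$ for the set of
measurements implemented by protocols and $\LC$ for its closure. An
\emph{LOCC class} is any set $\mathcal C$ with
$\LN\subseteq\mathcal C\subseteq\LC$. Allowing infinitely many rounds, or
infinitely many outcomes in a round, yields such a class~\cite{CLMOW14}. The
implementation problem for $\mathcal C$ is the following:
\begin{quote}
Given a rational measurement $E$, decide whether $E\in\mathcal C$.
\end{quote}
For a bipartite state $\rho$ and given output spaces, let $\Reach(\rho)$ be
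the set of images of $\rho$ under channels implemented by protocols. The exact
version of the conversion problem is the following:
\begin{quote}
Given rational states $\rho$ and $\sigma$, decide whether
$\sigma\in\Reach(\rho)$.
\end{quote}
In the other versions, $\Reach(\rho)$ is replaced by its closure or by a set
in between.

By~\cite{CLMOW14}, a protocol with $r$ rounds can be replaced by an equivalent
one with $r$ rounds whose branching is bounded by an explicit function of $r$,
the dimensions and the number of outcomes. Implementability in $r$ rounds is
therefore a first-order statement about the real field, and so it is
decidable. Separability is decidable for a similar reason. Hence our lower
bound for the implementation problem automatically holds for separable inputs.

To treat all versions at once, we reduce from a pair of \emph{recursively
inseparable} sets. These are disjoint sets of natural numbers such that no
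decidable set contains the first and is disjoint from the second.

\section{Splitting trees}

Let $X$ and $Y$ be finite-dimensional real vector spaces. A \emph{splitting
tree} is a finite rooted tree in which each node $w$ carries a point
$z_w=(x_w,y_w)\in X\times Y$ and a weight $p_w>0$. The root has weight~$1$. At
each inner node $w$, the children $w'$ satisfy
\[p_w=\sum_{w'}p_{w'},\qquad p_wz_w=\sum_{w'}p_{w'}z_{w'},\]
and either all of them have $y_{w'}=y_w$ (a split by Alice) or all of them
have $x_{w'}=x_w$ (a split by Bob).

A continuous function $f\colon X\times Y\to\R$ is \emph{bi-convex} if it is
convex in each argument when the other is fixed. \emph{Bi-affine} functions
are defined in the same way. By induction on the tree, every bi-convex $f$
satisfies
\begin{equation}\label{eq:jensen}
f(z_{\mathrm{root}})\le\sum_{w\text{ leaf}}p_wf(z_w).
\end{equation}
The \emph{hull} of a nonempty compact set $T\subseteq X\times Y$ is
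\[H(T)=\{z: f(z)\le0\text{ for every bi-convex $f$ with $f\le0$ on $T$}\}.\]
It is closed and lies between $T$ and the convex hull of $T$, so it is
compact. A bi-affine function that vanishes on $T$ vanishes on $H(T)$.

The next lemma lets us examine the hull one region at a time. It is a form of
the locality principle for directionally convex
hulls~\cite{Kirchheim03,Matousek01}, and we include the standard gluing proof.

\begin{lemma}\label{lem:local}
Let $W$ be a relatively open subset of $H=H(T)$, and let
$R=(\overline W\setminus W)\cup(T\cap W)$. For every $z\in W$ there is a
finitely supported probability measure $\nu$ on $R$ such that
$\int h\,d\nu=h(z)$ for all bi-affine~$h$.
\end{lemma}
\begin{proof}
The set $R$ is the union of $\overline W\cap(H\setminus W)$ and
$T\cap\overline W$, so it is compact. Let $\Phi(x,y)=(x,y,x\otimes y)$. We
have to show that $\Phi(z)$ lies in the convex hull of $\Phi(R)$. If it does
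not, separation gives a bi-affine $h$ with $h(z)>0$ and $h<0$ on~$R$. Let
\[U=\{z':\operatorname{dist}(z',W)<
\min(1,\operatorname{dist}(z',H\setminus W))\},\]
where the distance to the empty set is infinite. This set is open and bounded,
$U\cap H=W$, and $\partial U\cap H\subseteq\overline W\setminus W$. Thus the
compact set $\partial U\cap\{h\ge0\}$ does not meet~$H$. By taking the maximum
of $0$ and finitely many functions from the definition of $H$, we obtain a
bi-convex $g\ge0$ that vanishes on $T$ and is positive on this compact set.
After scaling, $g>h$ on all of $\partial U$.

Define $f=\max(g,h)$ on $U$ and $f=g$ elsewhere. Near each point of
$\partial U$ we have $f=g$. Convexity along a line is a local property, so $f$
is bi-convex. Since $T\cap U\subseteq R$, the function $f$ vanishes on~$T$.
But $f(z)>0$, which contradicts $z\in H$.
\end{proof}

We will pass from exact to approximate protocols by the following observation.

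\begin{lemma}\label{lem:penalty}
Let $F$ and $\ell\ge0$ be continuous functions on a compact space, and suppose
that $F\le0$ wherever $\ell=0$. For every $\varepsilon>0$ there is $M>0$ such
that $F\le\varepsilon+M\ell$.
\end{lemma}
\begin{proof}
On the compact set $\{F\ge\varepsilon\}$, the function $F$ is bounded and
$\ell$ is bounded away from~$0$.
\end{proof}

\section{Undecidability of implementation}

\begin{theorem}\label{thm:meas}
There are a dimension $d$ and a finite set $O$ such that the implementation
problem for measurements on $\C^d\otimes\C^d$ with outcome set $O$ is
undecidable for every LOCC class.
\end{theorem}

We will fix recursively inseparable sets $\Acc$ and $\Rej$ and compute, from
$n\in\mathbb N$, a tuple $E^n$ of rational matrices such that
\begin{equation}\label{eq:goal}
n\in\Acc\ \Rightarrow\ E^n\in\LN,\qquad
n\in\Rej\ \Rightarrow\ E^n\notin\LC .
\end{equation}
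Since one can test whether $E^n$ is a measurement at all, this proves the
theorem. We first simulate a machine by splitting trees and then translate
points into operators.

\subsection{Simulating a two-counter machine}

A two-counter machine has instructions $\iota_1,\dots,\iota_m$. An instruction
may increment a counter and jump. It may test a counter, jump to one place if
the counter is zero, and otherwise decrement it and jump to another. It may
also stop and accept, or stop and reject. On input $n$, the machine starts at
$\iota_1$ with counter values $n$ and~$0$.

By Minsky's simulation~\cite{Minsky67}, there is such a machine that on input
$2^j$ runs the $j$th Turing machine on $j$, accepts if the output is $0$, and
rejects if the output is~$1$. By the usual diagonal argument, its sets $\Acc$
and $\Rej$ of accepted and rejected inputs are recursively inseparable. We fix
this machine. We may assume that $\iota_m$ is its only accepting instruction.
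We may also assume that $\iota_1$ and $\iota_2$ increment the second counter
and jump to $\iota_2$ and $\iota_3$ respectively, since later instructions can
undo this.

We encode the configuration with instruction $\iota_i$ and counter values
$n_1,n_2$ by the point $(i,2^{-n_1},2^{-n_2})$ of the box
$Q=[-2,m]\times[0,1]^2$. A point of $Q$ is \emph{accepting} if its first
coordinate is~$m$. Let $o=(0,0,0)$. The \emph{successor relation}
$\Gamma\subseteq Q\times Q$ is the union of the following rational polytopes,
which we call \emph{pieces}. The parameters $\xi,\xi_1,\xi_2$ range over
$[0,1]$.
\begin{itemize}
\item If $\iota_i$ increments the first counter and jumps to $\iota_j$, there
is a piece consisting of the pairs $((i,\xi_1,\xi_2),(j,\xi_1/2,\xi_2))$.
\item If $\iota_i$ tests the first counter, with targets $\iota_j$ for zero
and $\iota_{j'}$ otherwise, there are two pieces. One consists of the pairs
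$((i,1,\xi_2),(j,1,\xi_2))$. The other consists of the pairs
$((i,\xi_1,\xi_2),(j',2\xi_1,\xi_2))$ with $\xi_1\le\frac12$.
\item Instructions for the second counter are treated symmetrically.
\item The \emph{initial piece} consists of the pairs $(o,(l,\xi,1))$ with
$l\in[-2,-1]$.
\item The \emph{plain entry} consists of the pairs $((-1,\xi,1),(1,\xi,1))$,
and the \emph{marked entry} consists of the pairs $((-2,\xi,1),(1,\xi,1))$.
\end{itemize}
Every point other than $o$ has at most one successor. On encoded
configurations, $\Gamma$ performs one step of the machine. We write $\Gamma_n$
for the relation obtained by shrinking the marked entry to the single pair
with $\xi=2^{-n}$.

Next we define the spaces $X$ and~$Y$. For each $k\in\mathbb Z/6\mathbb Z$
there is a \emph{slot} with coordinates
$(s_k,u_k,v_k)\in\R\times\R^3\times\R^3$. The even slots form Alice's space
$X=\R^{21}$, and the odd slots form Bob's space $Y=\R^{21}$. Let $[k;c,c']$ be
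the point of $X\times Y$ whose slot $k$ is $(1,c,c')$ and whose other slots
are zero. Put
\begin{align*}
C_k(c^-,c,c^+)&=[k;c^-,c]+[k+1;c,c^+],\\
D_k(c^-,c,c^+,c^{++})&=2\,[k;c^-,c]+[k+1;c,c^+]-[k+2;c^+,c^{++}].
\end{align*}
Then
\begin{equation}\label{eq:split}
C_k(c^-,c,c^+)=\tfrac12D_k(c^-,c,c^+,c^{++})+\tfrac12C_{k+1}(c,c^+,c^{++}).
\end{equation}
The three points agree in the component of the party who owns slot $k+1$, so
\eqref{eq:split} is a legal split by the other party. The points $C_k$ will
form the main line and the points $D_k$ its exits. This cyclic arrangement is
a six-phase relative of the four-point configuration in \cite{AH86,Tartar93}.

Let $\mathcal P$ be the following finite list of rational polytopes.
\begin{itemize}
\item For each $k$ and each piece $\gamma$, it contains the set $P_{k,\gamma}$
of all \emph{exits} $D_k(c^-,c,c^+,c^{++})$ with $(c,c^+)\in\gamma$ and
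$c^-,c^{++}\in Q$.
\item For each $k$, it contains the set $P_{k,\mathrm{acc}}$ of all
\emph{final points} $C_k(c^-,c,c^+)$ with $c$ accepting and $c^-,c^+\in Q$.
\end{itemize}
Let $T_n$ be the union of the polytopes obtained in the same way from the
pieces of $\Gamma_n$, and let $H_n=H(T_n)$.

The following bi-affine equations hold at all exits and final points, and
hence on~$H_n$:
\begin{gather}
s_0+s_2+s_4=1=s_1+s_3+s_5,\qquad s_js_{j+3}=0\quad\text{for all }j,
\label{eq:clock}\\
s_{j+1}v_j=s_ju_{j+1}\quad\text{for all }j.\label{eq:data}
\end{gather}
For example, at an exit $D_k$ both sides of \eqref{eq:data} equal $2c$ for
$j=k$, equal $-c^+$ for $j=k+1$, and vanish for the other~$j$.

We say that $z\in H_n$ is \emph{at corner $k$} if $s_k=s_{k+1}=1$ and all
other $s_j$ vanish. In that case $v_k=u_{k+1}$ by~\eqref{eq:data}. We denote
this vector by $\cur(z)$, and we put $\nxt(z)=v_{k+1}$. The following lemma
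says that a point of the hull has to follow the machine.

\begin{lemma}\label{lem:step}
Let $z\in H_n$ be at corner $k$, and suppose that $c=\cur(z)$ is not
accepting. Then $c$ has a successor in $\Gamma_n$, and there are points
$z_1,\dots,z_j\in H_n$ at corner $k+1$ such that $\nxt(z)$ is a convex
combination of $\cur(z_1),\dots,\cur(z_j)$. If $c$ has only one successor
$c^+$, then $\cur(z_i)=c^+$ for all~$i$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:local} to $W=H_n\cap\{s_ks_{k+1}>0\}$. By
\eqref{eq:clock}, the equations
\[s_{k+3}=s_{k+4}=0,\qquad s_k+s_{k+2}=1=s_{k+1}+s_{k-1},\qquad
s_{k+2}s_{k-1}=0\]
hold on $W$, and hence on $\overline W$. A point of $\overline W\setminus W$
has $s_k=0$ or $s_{k+1}=0$. By these equations it is at corner $k+1$ in the
first case and at corner $k-1$ in the second. The set $T_n\cap W$ consists of
the exits and final points with index~$k$. We thus obtain a measure $\nu$ on
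points of these four kinds that gives each bi-affine function the mean value
it has at~$z$.

The function $s_{k-1}s_k$ equals $1$ at corner $k-1$. It vanishes at $z$ and
at points of the other three kinds. So $\nu$ has no mass at corner $k-1$.

For $a\in\R^3$ and an index $i$, consider the bi-affine function
\[h_{i,a}=\langle v_i-s_ia,\;u_{i+1}-s_{i+1}a\rangle .\]
Equation~\eqref{eq:data} gives $u_{k+2}=0$ at corner $k$ and $v_k=0$ at corner
$k+1$. This yields the following values, where the column for corner $k$
applies both to $z$ and to the final points.
\[
\begin{array}{c|ccc}
 &\text{corner }k& D_k(\cdot,b,b^+,\cdot)&\text{corner }k+1\\ \hline
h_{k,a}&\|\cur-a\|^2&2\|b-a\|^2&0\\
s_ks_{k+1}&1&2&0\\
v_{k+1}+u_{k+2}&\nxt&0&2\cur\\
h_{k+1,a}&0&-\|b^+-a\|^2&\|\cur-a\|^2
\end{array}
\]
Take $a=c$ in the first row. The function is nonnegative on the support of
$\nu$ and has mean~$0$, so it vanishes on the support. Since $c$ is not
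accepting, the support contains no final point. Moreover, every exit in the
support has $b=c$.

By the second row, the exits have total mass $\frac12$. In particular, $c$ has
a successor. The remaining mass $\frac12$ lies on points $z_1,\dots,z_j$ at
corner $k+1$, and the third row gives $\nxt(z)=\sum_i2\nu(z_i)\cur(z_i)$.

Finally, suppose that $c^+$ is the only successor of~$c$. Then every exit in
the support has $b^+=c^+$. The fourth row with $a=c^+$ gives
$\sum_i\nu(z_i)\|\cur(z_i)-c^+\|^2=0$.
\end{proof}

\begin{lemma}\label{lem:reject}
Let $n\in\Rej$, and let $a\in Q$ have first coordinate less than $-1$. Then
$C_0(o,o,a)\notin H_n$.
\end{lemma}
\begin{proof}
Otherwise Lemma~\ref{lem:step} gives a point $z\in H_n$ at corner $1$ such
that $\cur(z)$ has first coordinate less than~$-1$. By the same lemma,
$\cur(z)$ has a successor in $\Gamma_n$, so $\cur(z)=(-2,2^{-n},1)$. From here
on, successors are unique. By induction, every encoded configuration in the
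computation on $n$ equals $\cur(z')$ for some corner point $z'\in H_n$. The
last configuration is not accepting and has no successor, which contradicts
Lemma~\ref{lem:step}.
\end{proof}

For the other direction, let $l\in\{-1,-2\}$ and $n\in\mathbb N$. Put
$c_{-1}=c_0=o$ and $c_1=(l,2^{-n},1)$, and let $c_2,c_3,\dots$ be the encoded
computation on~$n$. Our assumption on $\iota_1$ and $\iota_2$ gives
\begin{equation}\label{eq:start}
c_2=(1,2^{-n},1),\qquad c_3=(2,2^{-n},\tfrac12),\qquad
c_4=(3,2^{-n},\tfrac14).
\end{equation}
If $n\in\Acc$, the sequence ends in an accepting point $c_\tau$ with
$\tau\ge4$, and we put $c_{\tau+1}=o$. Applying \eqref{eq:split} $\tau$ times
produces a splitting tree $\mathcal T(l,n)$ with root $C_0(o,o,c_1)$. Its
leaves are the exits
\begin{equation}\label{eq:leaves}
D_t(c_{t-1},c_t,c_{t+1},c_{t+2})\quad\text{of weight }2^{-t-1}
\qquad(0\le t<\tau)
\end{equation}
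and the final point $C_\tau(c_{\tau-1},c_\tau,o)$ of weight $2^{-\tau}$. We
label the $t$th exit by $P_{t,\gamma}$, where $\gamma$ is the piece used in
the step from $c_t$ to $c_{t+1}$. We label the final point by
$P_{\tau,\mathrm{acc}}$. Slot indices are read modulo~$6$ throughout.

\subsection{Hiding the computation}

Our measurement will depend linearly on the second moments of the leaves. The
moments of $\mathcal T(l,n)$ depend on the entire computation, so a reduction
cannot output them. We therefore mix in other accepting computations until the
unknown part cancels.

Let $z_{P,i}=(x_{P,i},y_{P,i})$, for $1\le i\le r_P$, be the vertices of
$P\in\mathcal P$. The \emph{coordinates} of a point $z\in P$ are the
lexicographically least probability vector $\lambda$ with
$z=\sum_i\lambda_iz_{P,i}$. They are rational and computable if $z$ is
rational. A splitting tree is \emph{labelled} if each leaf $w$ is assigned a
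polytope in $\mathcal P$ that contains it. Let $\lambda_w$ be its coordinates
there. The \emph{moment} of the tree is the tuple $N=(N_P)_{P\in\mathcal P}$
of symmetric matrices
\[N_P=\sum_{w\text{ labelled }P}p_w\,\lambda_w\lambda_w^{\mathsf T}.\]
All its entries lie in $[0,1]$. The root of the tree is a linear function of
the moment, namely $\sum_{P,i,j}N_P(i,j)\,z_{P,i}$.

For any tuple $N$ of real symmetric matrices of these sizes, define
\[S(N)=\Big\{\sum_i|\mu_i|\,z_{P,i}\;:\;P\in\mathcal P,\
\mu\in N_P\C^{r_P},\ \sum_i|\mu_i|=1\Big\}.\]

\begin{lemma}\label{lem:pad}
There are a rational point $z^*=(x^*,y^*)$ and a computable sequence
$(N^n)_{n\in\mathbb N}$ of tuples of rational symmetric matrices with the
following properties.
\begin{enumerate}
\item If $n\in\Acc$, then $N^n$ is the moment of a labelled splitting tree
with root~$z^*$.
\item If $n\in\Rej$, then some bi-convex $f$ satisfies $f(z^*)>0$ and $f\le0$
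on $S(N^n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $n\in\Acc$, let $N(l,n)$ be the moment of $\mathcal T(l,n)$. The number
$l$ occurs only in $c_1$, and $c_1$ occurs only in the leaves
\eqref{eq:leaves} with $t\le2$. By \eqref{eq:start}, these three leaves are
defined and computable for \emph{every}~$n$. Let $\Delta(n)$ be their
contribution to the moment for $l=-2$ minus their contribution for $l=-1$.
Then
\[\Delta(n)=N(-2,n)-N(-1,n)\qquad\text{for }n\in\Acc .\]

Let $\mathcal K$ be the convex hull of $\{N(-1,n):n\in\Acc\}$. Choose a
maximal affinely independent set of these generators, and let $N^*$ be its
barycentre. This is a rational point in the relative interior of~$\mathcal K$.
Since $\mathcal K$ is bounded, there is a rational $\delta\in(0,1)$ such that
\[\frac{N^*-\delta N}{1-\delta}=N^*+\frac{\delta}{1-\delta}(N^*-N)
\in\mathcal K\qquad\text{for all }N\in\mathcal K .\]
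We define
\[N^n=N^*+\delta\,\Delta(n).\]
The data $N^*$ and $\delta$ are finitely many rational numbers that do not
depend on~$n$. So the sequence is computable, although we have not said how to
find these constants.

The root of $\mathcal T(l,n)$ is $C_0(o,o,(l,2^{-n},1))$, and the map
$a\mapsto C_0(o,o,a)$ is affine. Hence the root function sends $N^*$ to
$C_0(o,o,(-1,\xi^*,1))$ for some rational $\xi^*\in[0,1]$. Put
\[z^*=C_0(o,o,(-1-\delta,\xi^*,1)).\]

Let $n\in\Acc$. Then $N^n=\delta N(-2,n)+(N^*-\delta N(-1,n))$. By the choice
of $\delta$, this is a convex combination of the moments of $\mathcal T(-2,n)$
and of finitely many trees $\mathcal T(-1,n')$. The roots of all these trees
have the same $X$-component. We can therefore join the trees by one split by
Bob and obtain a labelled tree with moment~$N^n$. By linearity of the root
function, its root is~$z^*$.

Now let $n\in\Rej$. Lemma~\ref{lem:reject} gives $z^*\notin H(T_n)$, so it is
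enough to show that $S(N^n)\subseteq T_n$. A polytope $P$ that does not come
from the marked entry is contained in $T_n$, and it contributes only points
of~$P$. Suppose that $P=P_{k,\gamma}$, where $\gamma$ is the marked entry. No
leaf with $l=-1$ has this label. So $N^n_P=0$ if $k\ne1$, and
$N^n_P=\frac\delta4\lambda\lambda^{\mathsf T}$ if $k=1$, where $\lambda$ is
the coordinate vector of $D_1(c_0,c_1,c_2,c_3)$ with $c_1=(-2,2^{-n},1)$. Thus
$P$ contributes at most this one exit, which belongs to~$T_n$.
\end{proof}

\subsection{From points to operators}

Choose rational affine bijections $\alpha$ and $\beta$ from $X$ and $Y$ onto
the hyperplane of $\R^{22}$ on which the entries sum to~$1$. We require that
$\alpha(x^*)$ and $\beta(y^*)$ are the uniform distribution and that all
vectors $\alpha(x_{P,i})$ and $\beta(y_{P,i})$ are strictly positive. This can
be achieved by making the linear parts small. Let $q$ be a common denominator
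of the entries of these vectors. Put $r=\max_Pr_P$ and $d=22qr$.

Divide the standard basis of $\C^d$ into $22$ \emph{blocks} of size $qr$, and
each block into $r$ parts of size~$q$. For an operator $A$ on $\C^d$, let
$\pi(A)$ be the vector of the traces of its $22$ diagonal blocks. For nonzero
positive semidefinite $A$ and $B$, define
\[x(A)=\alpha^{-1}\big(\pi(A)/\tr A\big),\qquad
y(B)=\beta^{-1}\big(\pi(B)/\tr B\big).\]
For a unit vector $\varphi$ we abbreviate $x(\varphi\varphi^\dagger)$ to
$x(\varphi)$, and likewise for~$y$.

For $P\in\mathcal P$, let $U_P$ be the following $d\times r_P$ matrix. For
each $j$, its $i$th column has the entry $q^{-1/2}$ in the first
$q\,\alpha(x_{P,i})_j$ places of part $i$ of block~$j$. All other entries are
zero. Define $V_P$ in the same way from $\beta(y_{P,i})$. The columns of each
matrix are unit vectors with disjoint supports. So both matrices are
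isometries, and every unit vector $t\in\C^{r_P}$ satisfies
\begin{equation}\label{eq:lift}
\big(x(U_Pt),\,y(V_Pt)\big)=\sum_i|t_i|^2z_{P,i}.
\end{equation}

Let $G$ be the group of signed permutation matrices on $\C^d$ that map each
block to itself. Conjugation by $G$ leaves $\pi$ unchanged. Averaging an
operator over $G$ makes it diagonal and constant on each block. Let
$\hat A(x)$ be the diagonal matrix with entry $22\,\alpha(x)_j$ on block~$j$,
and define $\hat B(y)$ in the same way from~$\beta$. Then every unit vector
$\varphi$ satisfies
\begin{equation}\label{eq:twirl}
\hat A(x(\varphi))=\hat B(y(\varphi))=
\frac d{|G|}\sum_{g\in G}g\varphi\varphi^\dagger g^\dagger .
\end{equation}

For a real symmetric matrix $Z$, define
\[\Theta(Z)=\sum_{i,j}Z_{ij}\ket{ii}\bra{jj}
+\sum_{i<j}Z_{ij}\big(\ket{ij}+\ket{ji}\big)\big(\bra{ij}+\bra{ji}\big).\]
We need two facts about this operator. First, every vector in its range is a
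symmetric tensor whose diagonal lies in the complex column space of~$Z$.
Second, let $\lambda$ be a probability vector, and let
$t_i=\pm\sqrt{\lambda_i}$ with independent uniform signs. Expanding
$t\otimes t=\sum_i\lambda_i\ket{ii}+\sum_{i<j}t_it_j(\ket{ij}+\ket{ji})$ gives
\begin{equation}\label{eq:signs}
\mathbb E\big[(t\otimes t)(t\otimes t)^\dagger\big]
=\Theta(\lambda\lambda^{\mathsf T}).
\end{equation}

We can now define the instances. Let $O=\mathcal P\times G\times G$ and
\[E^n_{P,g,g'}=\frac{d^2}{|G|^2}\,(gU_P\otimes g'V_P)\,\Theta(N^n_P)\,
(gU_P\otimes g'V_P)^\dagger .\]
The entries of $U_P\otimes V_P$ are $0$ and $1/q$. So these matrices are
rational, symmetric and computable from~$n$. The next two lemmas
establish~\eqref{eq:goal}.

\begin{lemma}\label{lem:complete}
If $n\in\Acc$, then $E^n\in\LN$.
\end{lemma}
\begin{proof}
Take the tree from Lemma~\ref{lem:pad}. The weight $p_w$ is the product of the
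branching probabilities on the path to~$w$. Write $p_w=p^A_wp^B_w$, where the
two factors collect the splits by Alice and by Bob. Put
$A_w=p^A_w\hat A(x_w)$ and $B_w=p^B_w\hat B(y_w)$. These operators equal $I$
at the root. They are positive definite, because each $z_w$ is a convex
combination of vertices. Since $\hat A$ and $\hat B$ are affine, they describe
a protocol.

We extend this protocol at each leaf $w$, with label $P$ and
coordinates~$\lambda$. Alice draws and announces uniform signs, which define
$t_i=\pm\sqrt{\lambda_i}$. By \eqref{eq:lift}, we have $x(U_Pt)=x_w$ and
$y(V_Pt)=y_w$. Alice splits her operator according to \eqref{eq:twirl} with
$\varphi=U_Pt$ and obtains an outcome~$g$. Bob does the same with
$\varphi=V_Pt$ and obtains~$g'$. They output $(P,g,g')$. By \eqref{eq:signs},
the subtree at $w$ contributes
\[p_w\,\frac{d^2}{|G|^2}\,(gU_P\otimes g'V_P)\,
\Theta(\lambda\lambda^{\mathsf T})\,(gU_P\otimes g'V_P)^\dagger\]
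to this outcome. Summing over the leaves labelled $P$ gives $E^n_{P,g,g'}$.
\end{proof}

\begin{lemma}\label{lem:sound}
Let $n\in\Rej$, and let $\Pi_\kappa$ be the orthogonal projection onto the
kernel of $E^n_\kappa$. There is $\eta>0$ such that
$\sum_\kappa\tr(\Pi_\kappa E_\kappa)\ge\eta$ for all $E\in\LN$. In particular,
$E^n\notin\LC$.
\end{lemma}
\begin{proof}
Let $f$ be the function from Lemma~\ref{lem:pad}. For an outcome $\kappa$ and
unit vectors $\varphi,\chi\in\C^d$, put
$\ell(\kappa,\varphi,\chi)=\|\Pi_\kappa(\varphi\otimes\chi)\|^2$.

Suppose that $\ell(\kappa,\varphi,\chi)=0$, where $\kappa=(P,g,g')$. Then
$\varphi\otimes\chi$ lies in the range of $E^n_\kappa$. So it is the image
under $gU_P\otimes g'V_P$ of a unit vector in the range of $\Theta(N^n_P)$.
Local isometries preserve tensor rank, so that vector is a symmetric product
vector. It therefore equals $t\otimes t$ for a complex unit vector $t$, and
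$(t_i^2)_i$ lies in the column space of~$N^n_P$. By \eqref{eq:lift}, the point
$(x(\varphi),y(\chi))$ lies in $S(N^n)$, where $f\le0$. (This use of product
vectors in a range follows~\cite{Horodecki97}.) Lemma~\ref{lem:penalty} now
gives $M>0$ such that, for all $\kappa,\varphi,\chi$,
\begin{equation}\label{eq:pen}
f(x(\varphi),y(\chi))\le\tfrac12f(z^*)+M\,\ell(\kappa,\varphi,\chi).
\end{equation}

Consider any protocol, and let $E$ be the measurement it implements. We let
both parties finish by measuring in an orthonormal basis, without changing the
output. We also delete all nodes with $A_w=0$ or $B_w=0$. Give each remaining
node the point $(x(A_w),y(B_w))$ and the weight $p_w=\tr A_w\tr B_w/d^2$.
Since $\pi$ is linear, this is a splitting tree, and its root is~$z^*$. At a
leaf,
$A_w\otimes B_w=d^2p_w\,\varphi_w\varphi_w^\dagger\otimes\chi_w\chi_w^\dagger$
for unit vectors $\varphi_w$ and~$\chi_w$. So \eqref{eq:jensen} and
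\eqref{eq:pen} give
\[f(z^*)\le\tfrac12f(z^*)+\frac M{d^2}\sum_\kappa\tr(\Pi_\kappa E_\kappa).\]
This proves the bound with $\eta=d^2f(z^*)/(2M)$. The bound passes to the
closure, whereas the sum vanishes for~$E^n$.
\end{proof}

This completes the proof of Theorem~\ref{thm:meas}.\qed

\subsection{Consequences}

\begin{corollary}
Let $d$ and $O$ be as in Theorem~\ref{thm:meas}. No computable function of a
rational measurement in $\LN$ bounds the number of rounds needed to implement
it. Moreover, no LOCC class is semialgebraic.
\end{corollary}
\begin{proof}
By Section~\ref{sec:problems}, a computable bound would make $\LN$ decidable.
For the second claim, note that the three leaves defining $\Delta(n)$ depend
affinely on $2^{-n}$, and that coordinates are semialgebraic functions of a
point. Hence $E^n$ is a semialgebraic function of~$2^{-n}$. A semialgebraic
subset of $\R$ is a finite union of points and intervals. So if $\mathcal C$
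were semialgebraic, then $\{n:E^n\in\mathcal C\}$ would be finite or cofinite.
But this set separates $\Acc$ from $\Rej$.
\end{proof}

In particular, no semidefinite programme describes $\LN$ or $\LC$ exactly in
this dimension, even with auxiliary variables.

In \emph{state discrimination}, the parties receive the state $\rho_\kappa$
with probability $p_\kappa$ and have to guess~$\kappa$. A measurement $E$
succeeds with probability $\sum_\kappa p_\kappa\tr(\rho_\kappa E_\kappa)$.

\begin{corollary}\label{cor:disc}
Given rational bipartite states and rational probabilities, it is undecidable
whether some protocol attains the best success probability of an unrestricted
measurement. It is also undecidable whether the supremum over all protocols
equals that probability.
\end{corollary}
\begin{proof}
If $E^n$ is not a measurement, then $n\notin\Acc$. Otherwise, let $\Pi_\kappa$
be the projection onto the kernel of $E^n_\kappa$, which is rational. Put
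$s=\sum_\kappa\tr(I-\Pi_\kappa)$, and define the ensemble by
$p_\kappa\rho_\kappa=(I-\Pi_\kappa)/s$, omitting zero terms. A measurement $E$
succeeds with probability
$\big(d^2-\sum_\kappa\tr(\Pi_\kappa E_\kappa)\big)/s$. So the optimum is
$d^2/s$, and $E^n$ attains it. If $n\in\Acc$, then a protocol attains it by
Lemma~\ref{lem:complete}. If $n\in\Rej$, then all protocols fall short by at
least $\eta/s$ by Lemma~\ref{lem:sound}.
\end{proof}

Theorem~\ref{thm:meas} also covers channels. Define the linear map
\[\Lambda^n(Z)=\sum_{\kappa\in O}\tr(E^n_\kappa Z)\,\ket\kappa\bra\kappa ,\]
where the output belongs to Alice. If $n\in\Acc$, then a protocol
implements~$\Lambda^n$. If $n\in\Rej$, then $\Lambda^n$ is not a limit of
channels implemented by protocols. Otherwise Alice could measure their
outputs, and we would have $E^n\in\LC$.

\section{Undecidability of conversion}

\begin{theorem}\label{thm:conv}
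There are a rational bipartite state $\rho$ and fixed output spaces with the
following property. For every set $\mathcal C$ between $\Reach(\rho)$ and its
closure, it is undecidable whether a given rational state belongs
to~$\mathcal C$.
\end{theorem}

A channel is determined by its action on a single state that is suitably
correlated with a reference system. In the conversion problem, however, Alice
and Bob control everything, including the reference. We therefore store the
reference in an entangled subspace on which they cannot act without leaving
it. That a lack of local symmetries obstructs LOCC transformations is known
for multipartite pure states~\cite{GKW17}. We need a version for subspaces
that also covers singular operators.

\begin{lemma}\label{lem:rigid}
For every $e\ge6$ there is an $e$-dimensional subspace
$\mathcal S\subseteq\C^{2e+1}\otimes\C^{e+1}$ with a rational basis and the
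following property. If $K$ and $L$ are square matrices such that
$\{0\}\ne(K\otimes L)\mathcal S\subseteq\mathcal S$, then both are multiples
of the identity.
\end{lemma}
\begin{proof}
Let $\mathcal F_j$ be the space of complex polynomials in $\zeta$ of degree at
most~$j$. For $p\in\mathcal F_e$, let $\omega(p)$ be the coefficient of
$\zeta^2$ minus the coefficient of~$\zeta^3$. The hyperplane
$\mathcal V=\ker\omega$ has dimension $e$ and contains $1$, $\zeta$
and~$\zeta^e$. Let $S_p\colon\mathcal F_e\to\mathcal F_{2e}$ be multiplication
by~$p$. We identify tensors with matrices and put
$\mathcal S=\{S_p:p\in\mathcal V\}$.

The hypothesis says that $KS_pL^{\mathsf T}=S_{\phi(p)}$ for a nonzero linear
map $\phi\colon\mathcal V\to\mathcal V$. Multiplication by a nonzero
polynomial is injective, so $L^{\mathsf T}$ has an inverse~$J$. Thus
\begin{equation}\label{eq:mult}
K(pg)=\phi(p)\,J(g)\qquad(p\in\mathcal V,\ g\in\mathcal F_e).
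\end{equation}
It follows that $\phi(p)J(g)=\phi(1)J(pg)$ whenever $pg\in\mathcal F_e$.
Taking $g=1$ shows that $\phi(1)\ne0$. Let $\theta$ be the rational function
$\phi(\zeta)/\phi(1)$. Taking $p=\zeta$ repeatedly, and then $g=1$, we find
\begin{equation}\label{eq:subst}
J(g)=g(\theta)\,J(1),\qquad\phi(p)=p(\theta)\,\phi(1).
\end{equation}
Since $J$ is injective, $\theta$ is not constant. Write $\theta=a/b$ with
coprime polynomials $a$ and~$b$. From $\phi(\zeta^e)b^e=a^e\phi(1)$ we get
$\phi(1)=cb^e$ and $\phi(\zeta^e)=ca^e$ for a nonzero polynomial~$c$. Both
have degree at most~$e$. Hence $c$ is constant, and $a,b$ form a basis
of~$\mathcal F_1$.

So $\phi$ is the restriction of the automorphism $p\mapsto cb^ep(a/b)$ of
$\mathcal F_e$, which sends $(s\zeta+t)^e$ to $c(sa+tb)^e$. This automorphism
preserves $\mathcal V$, so it multiplies $\omega$ by a nonzero constant.
Consequently the linear map $s\zeta+t\mapsto sa+tb$ preserves, up to a factor,
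the binary form
\[\omega\big((s\zeta+t)^e\big)
=s^2\,t^{e-3}\Big(\tbinom e2t-\tbinom e3s\Big).\]
This form vanishes on three lines, with the distinct multiplicities $2$, $e-3$
and~$1$. The linear map fixes each of these lines, so it is scalar, and
$\theta=\zeta$.

Putting $g=p=\zeta^e$ in \eqref{eq:subst} now shows that $J(1)$ and $\phi(1)$
are constants. So $J$, $L$ and $\phi$ are scalar. The products $pg$ span
$\mathcal F_{2e}$, so $K$ is scalar by~\eqref{eq:mult}.
\end{proof}

Take $e=d^2$. In addition to their copies of $\C^d$, we give Alice the space
$\C^{2e+1}$ and Bob the space $\C^{e+1}$. We call these two spaces together
the \emph{reference}. Let $\psi_1,\dots,\psi_e$ be a rational basis of
$\mathcal S$, and let $\ket1,\dots,\ket e$ be the standard basis of
$\C^d\otimes\C^d$. Let $\rho$ be the normalisation of
\[\sum_{i,j}\psi_i\psi_j^\dagger\otimes\ket i\bra j
+\sum_i\psi_i\psi_i^\dagger\otimes I .\]
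Both sums are positive semidefinite. So $\rho$ is a rational state, and its
range is $\mathcal S\otimes\C^d\otimes\C^d$.

The linear map $\Lambda\mapsto(\id\otimes\Lambda)(\rho)$ is injective. Indeed,
suppose that it sends $\Lambda$ to~$0$. The operators $\psi_i\psi_j^\dagger$
are linearly independent, so $\Lambda(\ket i\bra j)=0$ for $i\ne j$ and
$\Lambda(\ket i\bra i)=-\Lambda(I)$. Summing over $i$ gives $\Lambda(I)=0$,
and hence $\Lambda=0$.

\begin{lemma}\label{lem:ref}
Let $\Lambda$ be a linear map from operators on $\C^d\otimes\C^d$ to operators
on a bipartite output space. If $(\id\otimes\Lambda)(\rho)$ lies in the
closure of $\Reach(\rho)$, then $\Lambda$ is a limit of channels implemented
by protocols.
\end{lemma}
\begin{proof}
Let $K$ and $L$ be linear maps from Alice's and Bob's entire input spaces to
their entire output spaces, in both cases including the reference. Let $\mu$
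be the maximally mixed state of the reference, and define the completely
positive map
\[\Lambda_{K,L}(Z)=\tr_{\mathrm{ref}}
\big[(K\otimes L)(\mu\otimes Z)(K\otimes L)^\dagger\big].\]
Let $\Pi$ project the reference onto $\mathcal S^\perp$. We put
\[\Out=(K\otimes L)\rho(K\otimes L)^\dagger,\qquad
\Sim=(\id\otimes\Lambda_{K,L})(\rho),\qquad \leak=\tr(\Pi\Out).\]

We claim that $\Sim-\Out$ is positive semidefinite whenever $\leak=0$. This is
clear if $\Out=0$, so assume that $\Out\ne0$. Expand
$K=\sum_aK_a\otimes F_a$ and $L=\sum_bL_b\otimes F'_b$, where $K_a,L_b$ act on
the reference and $F_a,F'_b$ are the matrix units of the other factors. The
range of $\rho$ is $\mathcal S\otimes\C^d\otimes\C^d$ and $\leak=0$, so every
$K_a\otimes L_b$ maps $\mathcal S$ into itself. Some $K_{a_0}\otimes L_{b_0}$
is nonzero on $\mathcal S$, and both of its factors are scalar by
Lemma~\ref{lem:rigid}. For any $a$, at least one of $K_a\otimes L_{b_0}$ and
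$(K_a+K_{a_0})\otimes L_{b_0}$ is nonzero on~$\mathcal S$. So $K_a$ is scalar
too, and the same argument applies to each~$L_b$. Thus $K=I\otimes K'$ and
$L=I\otimes L'$. This gives $\Sim=\Out$ and proves the claim.

Apply Lemma~\ref{lem:penalty} to the function
$\|\Sim-\Out\|_1-\tr(\Sim-\Out)$ on the pairs with $\|K\|_2=\|L\|_2=1$. Here
$\|\cdot\|_1$ is the trace norm and $\|\cdot\|_2$ the Frobenius norm. By
homogeneity, for each $\varepsilon>0$ there is $M$ such that all $K$ and $L$
satisfy
\begin{equation}\label{eq:simout}
\|\Sim-\Out\|_1\le\tr(\Sim-\Out)+\varepsilon\|K\|_2^2\|L\|_2^2+M\leak .
\end{equation}

Consider a protocol that turns $\rho$ into a state $\sigma'$, and let
$\Lambda'=\sum_w\Lambda_{K_w,L_w}$, summed over its leaves. The channel
$\Lambda'$ is implemented by a protocol: the parties prepare the product state
$\mu$, run the given protocol and discard the reference. Now sum
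\eqref{eq:simout} over the leaves. The trace terms cancel, because
$(\id\otimes\Lambda')(\rho)$ and $\sigma'$ both have trace~$1$. The sum of the
numbers $\|K_w\|_2^2\|L_w\|_2^2$ is the dimension $D$ of the entire input
space. Hence
\[\|(\id\otimes\Lambda')(\rho)-\sigma'\|_1\le\varepsilon D+M\tr(\Pi\sigma').\]
Let $\sigma'$ tend to $(\id\otimes\Lambda)(\rho)$ along a sequence of
protocols. Then $\tr(\Pi\sigma')\to0$. As $\varepsilon$ was arbitrary,
$(\id\otimes\Lambda')(\rho)\to(\id\otimes\Lambda)(\rho)$. By injectivity and
finite dimension, $\Lambda'\to\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The matrix $\sigma^n=(\id\otimes\Lambda^n)(\rho)$ is rational and computable
from $n$, and one can test whether it is a state. If $n\in\Acc$, then
$\sigma^n\in\Reach(\rho)$, since the parties can implement $\Lambda^n$ and
leave the reference alone. If $n\in\Rej$, then $\sigma^n$ lies outside the
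closure of $\Reach(\rho)$ by Lemma~\ref{lem:ref}. A decision procedure for
$\mathcal C$ would therefore separate $\Acc$ from $\Rej$.
\end{proof}

\section{Conclusion}

We have shown that LOCC implementation and single-copy LOCC conversion are
undecidable for two parties in fixed dimension, both exactly and with
vanishing error. The cause is unbounded classical interaction: both problems
are decidable when the number of rounds is given, and conversion between
bipartite pure states, where one-way communication suffices, has a simple
criterion~\cite{Nielsen99}.

Our proofs leave three questions open. The first is whether the problems are
decidable in small dimensions, such as for two qubits. The second is whether
perfect discrimination of mutually orthogonal states is decidable, since
Corollary~\ref{cor:disc} places no such restriction on the states. The third
is whether the distance from a given measurement to LOCC can be computed to
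any desired precision.

\end{document}
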